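\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathrm{e}}

\title{Almost All Eulerian Polynomials Are Irreducible,\\
with a Conditional Analogue for Bernoulli Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Eulerian polynomial $A_n$ is conjectured to be irreducible over the
rationals once the factor $x+1$, present for even $n$, is removed. The
Bernoulli polynomial $B_n$ is conjectured to be irreducible for every even
$n$. Both problems are decades old, and as far as we know the cases settled so
far have density zero.

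We prove two results. First, unconditionally, the Eulerian conjecture holds for
all but $O(X\exp(-(\log X)^{1/5}))$ indices $n\le X$, and for almost all $n$
the Galois group is the full hyperoctahedral group. Second, under the
Generalised Riemann Hypothesis, the Bernoulli conjecture holds for all but
$O(X^{1-\delta})$ even $n\le X$, for some $\delta>0$. The proofs adapt an idea
from work of Luca, Ouaknine, and Worrell on the Skolem Problem: reduction
modulo a well-chosen prime replaces a large index by a small one, and the
primes that behave badly for some small index are few.
\end{abstract}

\section{Introduction}

The Eulerian polynomials $A_n(x)$, for $n\ge1$, are defined by
\begin{equation}\label{eq:def}
\sum_{k\ge1}k^nx^{k-1}=\frac{A_n(x)}{(1-x)^{n+1}}\,.
\end{equation}
Thus $A_1=1$, $A_2=x+1$, $A_3=x^2+4x+1$, and $A_4=(x+1)(x^2+10x+1)$. Their
coefficients count permutations by descents, and they also govern cardinal
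spline interpolation. Their factorisation over the reals is described by a
classical theorem of Frobenius~\cite{Fro10}; see also~\cite{Pet15}.

\begin{theorem}\label{thm:frob}
The polynomial $A_n\in\Z[x]$ is monic and palindromic of degree $n-1$, and its
roots are real, negative, and simple.
\end{theorem}

It follows that $-1$ is a root exactly when $n$ is even. Put $A_n^*:=A_n$ for
odd $n$ and $A_n^*:=A_n/(x+1)$ for even $n$. The irreducibility conjecture
asserts that $A_n^*$ is irreducible over $\Q$ for every $n\ge3$. The problem
was studied by Heidrich~\cite{Hei84}, who showed that $A_n$ has an irreducible
factor of degree at least $P-1$, where $P$ is the largest prime not exceeding
$n$. This decides the matter when $n$ is extremely close to a prime, but for a
typical $n$ it leaves room for factors of low degree.

The companion problem for the Bernoulli polynomials, defined by
$te^{xt}/(e^t-1)=\sum_n B_n(x)t^n/n!$, asks whether $B_n$ is irreducible for
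every even $n\ge2$. Carlitz~\cite{Car52} proved this for $n=k(p-1)p^j$ with $p$
prime and $1\le k<p$. Further results on the factors of $B_n$ are due to
McCarthy~\cite{McC61}, Brillhart~\cite{Bri69}, and Kimura~\cite{Kim88}. Degrees
such as Carlitz's have density zero, by a theorem of Erd\H{o}s and
Wagstaff~\cite{EW80} on divisors of the form $p-1$. A positive proportion has
been reached for the $n$th-order Bernoulli and Euler polynomials of degree
$n$~\cite{AF02,FL23}. For $A_n^*$ and $B_n$ themselves we know of no earlier
result, conditional or not, that covers a set of positive density.

More is known for hypergeometric families. Filaseta~\cite{Fil87} proved that
almost all Bessel polynomials are irreducible, and Filaseta and
Trifonov~\cite{FT02} later removed the exceptions. Very recently
Deng~\cite{Den26} proved Stieltjes' irreducibility conjecture for the Legendre
polynomials, and Nguyen-Dang~\cite{ND26} determined their Galois groups. These
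results do not apply to the two families considered here.

Our starting point lies elsewhere. To study a zero $u_n=0$ of a linear
recurrence sequence, Luca, Ouaknine, and Worrell~\cite{LOW26} write $n=P+m$
with $P$ prime and $m$ small, and use the Frobenius map to turn the equation
into a congruence modulo $P$ at the index $m$. They call a prime \emph{bad} if
it divides one of the non-zero integers that arise in this way from small
sequences and small indices, and they show by a size estimate that bad primes
are rare. We apply this idea to the sequence $n\mapsto A_n(\alpha)$, where
$\alpha$ is a root of a putative factor. This sequence is not linearly
recurrent, but it admits a similar shift of index. We also extend the idea to
representations $n=k(p-1)+m$ with $k>1$. In Sec.~\ref{sec:shifts} we show that
almost every $n$ has many of these, even when the pair $(p,m)$ is confined to a
prescribed set.

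In Sec.~\ref{sec:euler} we deduce that $A_n^*$ is irreducible for all but
$O(X\exp(-(\log X)^{1/5}))$ indices $n\le X$ (Thm.~\ref{thm:euler}). In
Sec.~\ref{sec:galois} we show that its Galois group is
$C_2\wr S_{\lfloor(n-1)/2\rfloor}$, the largest that palindromy allows, for all
but $O(X/(\log X)^C)$ indices, with any $C>0$ (Thm.~\ref{thm:galois}). Both
results are unconditional. In Sec.~\ref{sec:bern} we assume the Generalised
Riemann Hypothesis for Dedekind zeta functions (GRH) and prove that $B_n$ is
irreducible for all but $O(X^{1-\delta})$ even $n\le X$ (Thm.~\ref{thm:bern}).
We thus settle the density-one form of the first conjecture, and conditionally
that of the second. We do not prove either conjecture for every $n$.

Two further debts should be recorded. Excluding factors of different degrees by
means of different primes is the strategy of Schur and
Filaseta~\cite{Fil87}. Reading off cycles in the Galois group from tame
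ramification is also a standard device; see~\cite{CH14} for its use with
Legendre polynomials.

\section{Background}\label{sec:background}

The letters $p,P,\ell$ denote primes, and $v_p$ is the valuation on
$\overline{\Q}_p$ with $v_p(p)=1$. We write $\e(\theta)=e^{2\pi i\theta}$. The
parameters $X$ and $Q$ are always sufficiently large. A side of a $p$-adic
Newton polygon of length $L$ and slope $\pm1/L$ corresponds to an irreducible
factor of degree $L$ over $\Q_p$.

We use Frobenius' formula
\begin{equation}\label{eq:stirling}
A_n(x)=\sum_{k=1}^n k!\,S(n,k)\,(x-1)^{n-k}\,,
\end{equation}
where $k!\,S(n,k)$ is the number of surjections from an $n$-set onto a $k$-set.
In particular $A_n(1)=n!$.

Let $b_j:=B_j(0)$. We have $B_n(x)=\sum_j\binom nj b_jx^{n-j}$,
$B_n(1-x)=(-1)^nB_n(x)$, $B_n(x+1)-B_n(x)=nx^{n-1}$, and $|b_j|\le j!$. By the
von Staudt--Clausen theorem, $b_j$ has a squarefree denominator composed of
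primes at most $j+1$. Moreover, for odd $p$, the number $pb_j$ is congruent
modulo $p$ to $-1$ if $j$ is a positive multiple of $p-1$, and to $0$
otherwise. Kummer's congruence states that $b_n/n\equiv b_r/r\pmod p$ for
positive even $n\equiv r\not\equiv0\pmod{p-1}$. See~\cite[Chap.~15]{IR90}.

Besides the Bombieri--Vinogradov theorem and the fundamental lemma of the
sieve, we need the following published results.

\begin{enumerate}
\item[(R1)] Heath-Brown~\cite{HB79}. If $p_j$ is the $j$th prime, then
$\sum_{p_j\le X}(p_{j+1}-p_j)^2\ll_\varepsilon X^{23/18+\varepsilon}$. Hence
$[n-\sqrt X,n]$ contains a prime for all but $O(X^{4/5})$ integers $n\le X$.

\item[(R2)] Goldfeld~\cite{Gol69}. For at least $(\frac12+o(1))x/\log x$ primes
$p\le x$, the number $p-1$ has a prime factor exceeding $\sqrt x$.

\item[(R3)] Koukoulopoulos~\cite{Kou15}. Fix $\varepsilon,C>0$. If $h\le x$ and
$1\le T^2\le h/x^{1/6+\varepsilon}$, then
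\[
\int_x^{2x}\sum_{q\le T}\max_{(a,q)=1}\Bigl|
\sum_{\substack{y<p\le y+h\\ p\equiv a\bmod q}}\log p-\frac{h}{\varphi(q)}
\Bigr|\,dy\ll\frac{hx}{(\log x)^C}\,.
\]

\item[(R4)] The large sieve in dual form~\cite[Chap.~7]{IK04}. If $\theta$ runs
over the fractions in $[0,1)$ with denominator at most $S$, then
$\sum_{1\le n\le X}|\sum_\theta c(\theta)\e(-n\theta)|^2
\le(X+S^2)\sum_\theta|c(\theta)|^2$ for all complex numbers $c(\theta)$.

\item[(R5)] Jones~\cite{Jon14}. A primitive subgroup of $S_N$ that contains a
non-trivial cycle with at least three fixed points contains the alternating
group.

\item[(R6)] Lagarias--Odlyzko, in Serre's form~\cite[Thm.~4]{Ser81}. Assume
GRH, and let $E/K$ be an abelian extension of number fields, with $d_E$ the
absolute discriminant of $E$. The number of unramified prime ideals of $K$ of
norm at most $x$ with a given Frobenius element is
\[
\frac{1}{[E:K]}\Bigl(\mathrm{Li}(x)
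+O\bigl(\sqrt x\,(\log d_E+[E:\Q]\log x)\bigr)\Bigr)\,,
\]
with an absolute implied constant.
\end{enumerate}

\section{Rough Primes and Small Shifts}\label{sec:shifts}

We shall impose conditions on $n$ modulo $p-1$ for many primes $p$ at once.
These moduli are never coprime. As in~\cite{BGM24}, the remedy is to work with
primes for which they have little in common; we select such primes with a
sieve.

Let $\mathcal I(Q)$ be the set of primes $p\equiv3\pmod4$ in $(2Q+1,4Q+1]$, and
let $\eta\in(0,1/20)$ be an absolute constant, to be fixed in a moment.

\begin{definition}
A prime $p\in\mathcal I(Q)$ is \emph{rough} if $(p-1)/2$ has no prime factor
$\ell\le Q^\eta$. The set of rough primes is denoted by $\mathcal P(Q)$.
\end{definition}

Put
\[
W:=\tfrac12\bigl(\mathrm{Li}(4Q+1)-\mathrm{Li}(2Q+1)\bigr)\,,\qquad
V:=\prod_{2<\ell\le Q^\eta}\Bigl(1-\frac1{\ell-1}\Bigr)\,,
\]
so that $WV\asymp Q/(\log Q)^2$. By the fundamental lemma of the
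sieve~\cite[Chap.~6]{IK04}, we may fix $\eta$ so small that, for all
non-negative weights $(a_p)_{p\in\mathcal I(Q)}$,
\begin{equation}\label{eq:sieve}
\Bigl|\sum_{p\in\mathcal P(Q)}a_p-WV\Bigr|\le\frac{WV}{10}
+\sum_f\Bigl|\sum_{\substack{p\in\mathcal I(Q)\\ p\equiv1\bmod f}}a_p
-\frac{W}{\varphi(f)}\Bigr|\,.
\end{equation}
Here $f$ runs over the odd squarefree integers up to $Q^{1/10}$ whose prime
factors are all at most $Q^\eta$. For $a_p=1$ the sum over $f$ is
$O(Q/(\log Q)^3)$ by the Bombieri--Vinogradov theorem, and so
\begin{equation}\label{eq:rough}
\#\mathcal P(Q)\ge\tfrac45WV\gg Q/(\log Q)^2\,.
\end{equation}

The next proposition plays the part that primes in short intervals play
in~\cite{LOW26}.

\begin{proposition}\label{prop:shift}
Let $Q\le\sqrt X$, $R\ge Q^\eta$, and $\epsilon\in\{0,1\}$. Let $\mathcal A$ be
a set of at least $QR/(\log Q)^4$ pairs $(p,m)$, each with $p\in\mathcal P(Q)$,
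$1\le m\le R$, and $m\equiv\epsilon\pmod2$. Then all but $O(XQ^{-\eta/2})$ of
the positive integers $n\le X$ with $n\equiv\epsilon\pmod2$ satisfy
\[
\#\{(p,m)\in\mathcal A: n\equiv m \bmod (p-1)\}\ge\frac{R}{4(\log Q)^4}\,.
\]
The implied constant is absolute.
\end{proposition}

\begin{proof}
Write each rough prime as $p=2q+1$, so that $Q<q\le2Q$, and let
\[
\mathcal A_q:=\{(m+\epsilon)/2:(2q+1,m)\in\mathcal A\}\subseteq[1,R]\,,
\qquad F_q(\theta):=\sum_{a\in\mathcal A_q}\e(a\theta)\,.
\]
With $u=(n+\epsilon)/2$, the number of pairs to be estimated is
\[
\nu(u):=\sum_q\#\{a\in\mathcal A_q:a\equiv u\bmod q\}
=\sum_q\frac1q\sum_{b\bmod q}F_q(b/q)\,\e(-bu/q)\,.
\]
The terms with $b=0$ contribute
$\mu:=\sum_q\#\mathcal A_q/q\ge R/(2(\log Q)^4)$. Every other fraction has
reduced denominator $s\in(Q^\eta,2Q]$, because the primes are rough. Therefore
\[
\nu(u)-\mu=\sum_{Q^\eta<s\le2Q}\ \sum_{\substack{b\bmod s\\(b,s)=1}}
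c(b/s)\,\e(-bu/s)\,,\qquad
c(b/s):=\sum_{q:\,s\mid q}\frac{F_q(b/s)}{q}\,.
\]
By orthogonality,
\[
\sum_{b\bmod s}|F_q(b/s)|^2
=s\cdot\#\{(a,a')\in\mathcal A_q^2:a\equiv a'\bmod s\}\le R^2+sR\,.
\]
Also $\sum_{q:\,s\mid q}1/q\le2/s$. The triangle inequality for the Euclidean
norm gives $\sum_b|c(b/s)|^2\le4(R^2+sR)/s^2$. By (R4), and since $Q^2\le X$,
\[
\sum_{1\le u\le X}(\nu(u)-\mu)^2\ll X\bigl(R^2Q^{-\eta}+R\log Q\bigr)
\ll XR^2Q^{-\eta}\log Q\,.
\]
Hence $\nu(u)<\mu/2$ for only $O(XQ^{-\eta}(\log Q)^9)$ values of $u$.
\end{proof}

\section{Reducible Eulerian Polynomials Are Sparse}\label{sec:euler}

\subsection{Shifting the Index}

Let $n\ge m\ge1$ with $n\equiv m\pmod{p-1}$. Then $k^n\equiv k^m\pmod p$ for
every $k$, so~\eqref{eq:def} gives
\begin{equation}\label{eq:shift}
A_n(x)\equiv(1-x)^{n-m}A_m(x)\pmod p\,.
\end{equation}
We first show that a factor of low degree cannot absorb any of the power of
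$1-x$.

\begin{lemma}\label{lem:factor}
Let $g\in\Z[x]$ be a monic divisor of $A_n$, of degree $d\ge2$.
\begin{enumerate}
\item[(i)] The coefficients of $g$ are positive, and $\log g(1)\ll d\log d$.
\item[(ii)] If $p>d+1$, $m\ge1$, and $m\equiv n\pmod{p-1}$, then $g$ divides
$A_m$ modulo $p$. In particular $d<m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\frac{k!\,S(n,k)}{n!}=\sum_{\substack{j_1+\dots+j_k=n\\ j_1,\dots,j_k\ge1}}
\frac1{j_1!\cdots j_k!}\,.
\]
Since $v_p(j!)\le(j-1)/(p-1)$ for $j\ge1$, this number has valuation at least
$-(n-k)/(p-1)$. Suppose that $\alpha\in\overline{\Q}_p$ satisfies
$v_p(\alpha-1)>1/(p-1)$. In the expansion of $A_n(\alpha)/n!$ given
by~\eqref{eq:stirling}, the term $k=n$ equals $1$ and all other terms have
positive valuation, so $A_n(\alpha)\ne0$. Thus every root of $A_n$ has
$v_p(\alpha-1)\le1/(p-1)$, and for every prime $p$,
\[
v_p(g(1))\le\frac{d}{p-1}\,.
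\]
The left side is an integer, so no prime $p>d+1$ divides $g(1)$.

The roots of $g$ are negative, so its coefficients are positive. By Mertens'
estimate, $\log g(1)\le d\sum_{p\le d+1}(\log p)/(p-1)\ll d\log d$. This
proves~(i).

For~(ii), $g$ is coprime to $1-x$ modulo $p$. By~\eqref{eq:shift}, $A_n$ and
$A_m$ agree modulo $p$ up to a power of $1-x$. Hence $g$ divides $A_m$ modulo
$p$, and $A_m$ is monic of degree $m-1$.
\end{proof}

For a prime close to $n$, the same congruence produces a large factor. This is
the local form of Heidrich's result; we include the short proof.

\begin{lemma}\label{lem:big}
Let $n=P+m-1$ with $P$ an odd prime and $1\le m<P$. Then $A_n=UU'$ with monic
$U,U'\in\Z_P[x]$, where $U(1+y)$ is an Eisenstein polynomial of degree $P-1$
and $U'\equiv A_m\pmod P$.
\end{lemma}

\begin{proof}
We have $A_n\equiv(x-1)^{P-1}A_m\pmod P$. The two factors are coprime because
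$P\nmid m!=A_m(1)$, so Hensel's lemma lifts them to $U$ and $U'$. As
$P\le n<2P$, we get $v_P(U(1))=v_P(n!)=1$.
\end{proof}

\subsection{Small Factors and Bad Primes}

Put $D_0:=(\log X)^{0.45}$. Call a monic irreducible $g\in\Z[x]$ \emph{small}
if it divides some Eulerian polynomial and $2\le\deg g\le D_0$.

\begin{proposition}\label{prop:small}
The number of $n\le X$ for which $A_n$ has a small factor is
$O(X^{1-\eta/5})$.
\end{proposition}

\begin{proof}
We bound two quantities: the number of small polynomials, and the number of
$n\le X$ for which a given one divides $A_n$.

By Lemma~\ref{lem:factor}(i), the coefficients of a small polynomial are
positive integers of size at most $\exp(O(D_0\log D_0))$. So there are at most
$\exp(O(D_0^2\log D_0))=X^{o(1)}$ small polynomials.

Now fix a small $g$, of degree $d$, and put $Q:=\sqrt X$ and $R:=X^{1/8}$.
Choose a prime $p_0\in(d+1,2d+2]$, and let $\mathcal M$ be the set of
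$m\in[1,R]$ congruent to $1$ or $2$ modulo $p_0-1$. Since $p_0-1$ is even,
$\mathcal M$ has $\gg R/\log X$ elements of each parity.

For $m\in\mathcal M$ we have $g\nmid A_m$, since otherwise
Lemma~\ref{lem:factor}(ii) with the prime $p_0$ would give $d<2$. Thus the
resultant of $g$ and $A_m$ is a non-zero integer. As $\alpha$ runs over the
roots of $g$ we have $\prod(1+|\alpha|)=g(1)$, and so
\[
|\mathrm{Res}(g,A_m)|=\prod_\alpha|A_m(\alpha)|\le(m!)^d\,g(1)^m
\le\exp\bigl(O(R(\log X)^2)\bigr)\,.
\]
Call a prime \emph{bad} if it divides one of these resultants, and \emph{good}
otherwise. There are $O(X^{1/4}(\log X)^2)$ bad primes. By~\eqref{eq:rough},
$\mathcal P(Q)$ therefore contains $\gg Q/(\log Q)^2$ good primes.

Fix a parity $\epsilon$. Let $\mathcal A$ consist of the pairs $(p,m)$ with
$p\in\mathcal P(Q)$ good and $m\in\mathcal M$ of parity $\epsilon$. Then
$\#\mathcal A\gg QR/(\log Q)^3$, so Prop.~\ref{prop:shift} applies. If
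$g\mid A_n$, no pair in $\mathcal A$ has $n\equiv m\pmod{p-1}$: by
Lemma~\ref{lem:factor}(ii), such a $p$ would divide $\mathrm{Res}(g,A_m)$.
Hence $g$ divides $A_n$ for only $O(X^{1-\eta/4})$ indices $n\le X$, uniformly
in $g$. Multiplying the two bounds completes the proof.
\end{proof}

\subsection{The Remaining Degrees}

\begin{theorem}\label{thm:euler}
The polynomial $A_n^*$ is irreducible over $\Q$ for all but
$O(X\exp(-(\log X)^{1/5}))$ integers $n\le X$.
\end{theorem}

\begin{proof}
It suffices to count the exceptions in $(X/2,X]$. By (R1) we may assume that
there is a prime $P\in[n-\sqrt X,n]$. By Lemma~\ref{lem:big}, $A_n^*$ then has
an irreducible factor of degree at least $P-1$. If $A_n^*$ is reducible, it has
another monic irreducible factor $g\in\Z[x]$, of degree $d\le n-P\le\sqrt X$.
The only possible rational root of $A_n$ is $-1$, which is not a root of
$A_n^*$, so $d\ge2$. By Prop.~\ref{prop:small} we may assume that $d>D_0$.

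Thus $D<d\le2D$ for one of the $O(\log X)$ numbers $D=2^jD_0<\sqrt X$ with
$j\ge0$. By Lemma~\ref{lem:factor}(ii),
\begin{equation}\label{eq:avoid}
n\not\equiv m\pmod{p-1}\qquad\text{for all }p>2D+1\text{ and }1\le m\le D\,.
\end{equation}
For each $D$ we count the $n\le X$ that satisfy~\eqref{eq:avoid}.

Suppose first that $D>\exp(\sqrt{\log X})$. Apply Prop.~\ref{prop:shift} for
each parity, with $Q=R=D$ and with $\mathcal A$ the set of all permitted pairs.
By~\eqref{eq:rough} this set is large enough. The count is therefore
$O(X\exp(-\frac\eta2\sqrt{\log X}))$.

Suppose next that $D_0\le D\le\exp(\sqrt{\log X})$. By (R2) with $x=8D$ and the
prime number theorem, at least $D/\log D$ primes $p\in(2D+1,8D]$ are such that
the largest prime factor of $p-1$ exceeds $\sqrt D$. Each value of that factor
arises from at most $8\sqrt D$ primes $p$, so at least $\sqrt D/(8\log D)$
distinct values occur. This exceeds $k:=\lfloor(\log X)^{0.21}\rfloor$. Choose
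$p_1,\dots,p_k\in(2D+1,8D]$ such that the largest prime factors $\ell_i$ of
$p_i-1$ satisfy $\sqrt D<\ell_1<\dots<\ell_k$.

Let $M_0:=1$ and $M_i:=\mathrm{lcm}(p_1-1,\dots,p_i-1)$. Since
$\ell_i\nmid M_{i-1}$, we have
\[
f_i:=\gcd(M_{i-1},p_i-1)\le(p_i-1)/\ell_i\le8\sqrt D\,.
\]
As $n$ runs through a residue class modulo $M_{i-1}$, its residue modulo
$p_i-1$ is equidistributed among the $(p_i-1)/f_i$ residues lying in one class
modulo $f_i$. At least $D/f_i-1\ge D/(2f_i)$ of these lie in $[1,D]$, which is
a proportion of at least $1/16$. By induction on $i$,
condition~\eqref{eq:avoid} confines $n$ to a proportion at most $(15/16)^k$ of
the classes modulo $M_k$. As $M_k\le(8D)^k\le X$, the count is at most
$2X(15/16)^k$.

Summing these bounds over $D$ proves the theorem.
\end{proof}

\section{The Inertia Argument}\label{sec:galois}

Put $N:=\lfloor(n-1)/2\rfloor$. The roots of $A_n^*$ form $N$ pairs
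$\{\alpha,1/\alpha\}$, so its Galois group $G$ over $\Q$ is a subgroup of the
hyperoctahedral group $C_2\wr S_N=\F_2^N\rtimes S_N$.

\begin{theorem}\label{thm:galois}
For every $C>0$, we have $G=C_2\wr S_N$ for all but $O(X/(\log X)^C)$ integers
$n\le X$.
\end{theorem}

\begin{proof}
We again work in $(X/2,X]$. Let $h:=\lfloor X^{1/4}\rfloor$ and
$J_n:=(n-9-h,\,n-9]$. We discard three sets of integers.

First, by Thm.~\ref{thm:euler}, we may assume that $A_n^*$ is irreducible.

Second, apply (R3) with $x=X/4$ and $x=X/2$, with $T=(\log X)^2$, and with
$C+2$ in place of $C$. The integrand is constant between consecutive integers.
So we may assume that
\begin{equation}\label{eq:ap}
\sum_{\substack{P\in J_n\\ P\equiv a\bmod q}}\log P\ge\frac{h}{2\varphi(q)}
\qquad\text{whenever }q\le(\log X)^2\text{ and }(a,q)=1\,.
\end{equation}

Third, call a pair $(P,m)$ with $10\le m\le h+9$ \emph{bad} if $P$ divides the
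discriminant of $A_m$. This discriminant is a non-zero integer by
Thm.~\ref{thm:frob}. It is at most $(m!)^{2m}$ in absolute value, because
$|\alpha-\beta|\le(1+|\alpha|)(1+|\beta|)$ and $\prod(1+|\alpha|)=m!$ over the
roots of $A_m$. Hence there are $O(X^{3/4}\log X)$ bad pairs. We discard every
$n$ of the form $P+m-1$ with $(P,m)$ bad.

Take a remaining $n$ and any prime $P\in J_n$, and factor $A_n=UU'$ as in
Lemma~\ref{lem:big}. The polynomial $U'$ is separable modulo $P$, so it splits
in an unramified extension of $\Q_P$. A root of $U$ generates a totally and
tamely ramified extension of degree $P-1$, which is cyclic because $\Q_P$
contains the $(P-1)$th roots of unity. Thus an inertia group at $P$ is
generated by an element $\sigma_P\in G$ that permutes the roots of $U$
cyclically and fixes all other roots.

The roots of $U$ are the roots of $A_n$ that reduce to $1$, so they form
$L_P:=(P-1)/2$ reciprocal pairs. The image of $\sigma_P$ in $S_N$ is therefore
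an $L_P$-cycle, and $N/2<L_P\le N-4$. On the roots of $U$, inversion commutes
with the full cycle $\sigma_P$, so it is a power of that cycle. Having order
two, it equals $\sigma_P^{L_P}$. Hence $\sigma_P^{L_P}$ is a vector of weight
$L_P$ in $\F_2^N$.

Let $\overline G$ be the image of $G$ in $S_N$, which is transitive. Suppose
that it has blocks of size $b$ with $2\le b\le N/2$. A block meeting the
support of the $L_P$-cycle cannot be fixed by the cycle, for it would then
contain the whole support. Such a block therefore contains no fixed point of
the cycle. So the support is a union of blocks, and $P\equiv1\pmod{2b}$ for
every prime $P\in J_n$. By~\eqref{eq:ap} there are at least $h/(2\log X)$ such
primes, which forces $b\le2\log X$. But then~\eqref{eq:ap} provides a prime in
$J_n$ congruent to $-1$ modulo $2b$, a contradiction.

Thus $\overline G$ is primitive, and by (R5) it contains the alternating group.
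A prime $P\equiv1\pmod4$ in $J_n$ gives a cycle of even length, so
$\overline G=S_N$.

Finally, $G\cap\F_2^N$ is now invariant under $S_N$. A prime $P\equiv3\pmod4$
in $J_n$ shows that it contains a vector of odd weight less than $N$. Adding to
this vector its image under a suitable transposition gives a vector of weight
two. So $G\cap\F_2^N$ contains every vector of even weight and one of odd
weight, and hence is all of $\F_2^N$.
\end{proof}

\section{Bernoulli Polynomials under GRH}\label{sec:bern}

The roots of $B_n$ can have size comparable to $n$, and we have no analogue of
the bound in Lemma~\ref{lem:factor}(i). The strategy is instead as follows. We
show that a suitable shift from $n$ to a small index $r$ forces $r$ to divide
the degree of any factor of degree at most $n/2$. We then find more such shifts
than that degree can have divisors.

\begin{lemma}\label{lem:bern}
Let $n=k(p-1)+r$, with $r$ even and $2\le r<k<p$. Suppose that $B_r$ has no
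root modulo $p$. Then, over $\Q_p$, the polynomial $B_n$ is the product of $p$
irreducible factors of degree $r$ and one irreducible factor of degree $n-rp$.
\end{lemma}

\begin{proof}
Note that $r\le p-3$, so $B_r$ has $p$-integral coefficients, and that
$n\equiv r-k\not\equiv0\pmod p$. By von Staudt--Clausen, $pB_n$ has
$p$-integral coefficients and reduces modulo $p$ to
\[
S_n(x):=\sum_{a\in\F_p}(x+a)^n\,.
\]
Put $w:=x^p-x$. Over $\F_p$ we have $\prod_a(1-(x+a)t)=1-t^{p-1}-wt^p$. Taking
the logarithmic derivative with respect to $t$ gives
\[
\sum_{m\ge1}S_mt^m=\frac{-t^{p-1}}{1-t^{p-1}-wt^p}
=-\sum_{i,j\ge0}\binom{i+j}{j}w^jt^{(i+1)(p-1)+jp}\,.
\]
A term contributing to $t^n$ has $j\equiv r\pmod{p-1}$ and $j\le n/p<k\le p-1$.
Hence $j=r$ and $i=k-r-1$, so that
\begin{equation}\label{eq:w}
pB_n(x)\equiv-\binom{k-1}{r}(x^p-x)^r\pmod p\,.
\end{equation}
The binomial coefficient is prime to $p$, as $r\le k-1<p$.

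For an integer $a\in[0,p-1]$, the congruences of Kummer and Fermat give
\[
\frac{B_n(a)}{n}=\frac{b_n}{n}+\sum_{i=0}^{a-1}i^{n-1}
\equiv\frac{b_r}{r}+\sum_{i=0}^{a-1}i^{r-1}=\frac{B_r(a)}{r}\not\equiv0\pmod p\,.
\]
Thus the constant term of $pB_n(a+y)$ has valuation $1$. By~\eqref{eq:w}, the
lowest power of $y$ with a unit coefficient is $y^r$. The Newton polygon
therefore has a side from $(0,1)$ to $(r,0)$. This yields an irreducible factor
of $B_n$ of degree $r$ whose roots reduce to $a$, and these $p$ factors are
distinct.

By~\eqref{eq:w} again, the highest power of $x$ with a unit coefficient in
$pB_n$ is $x^{rp}$, while the leading coefficient is $p$. The side from
$(rp,0)$ to $(n,1)$ yields the last factor.
\end{proof}

The following is our only use of GRH.

\begin{proposition}\label{prop:rootless}
Assume GRH. Let $\ell$ be a prime with $\frac12Q^{1/10}<\ell\le Q^{1/10}$, and
put $r=\ell-1$. Then $B_r$ has no root modulo $p$ for $\gg Q/(\log Q)^2$ primes
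$p\in\mathcal P(Q)$, uniformly in $\ell$.
\end{proposition}

\begin{proof}
The constant term of $B_r$ has $\ell$-adic valuation $-1$, and the other
coefficients are $\ell$-integral. So $B_r$ is irreducible, as Carlitz
observed, and the field $K=\Q(\theta)$ generated by a root is totally ramified
at $\ell$.

The coefficient of $x^{r-j}$ in $B_r$ is at most $r^j$ in absolute value, so
the roots have modulus at most $2r$. Let $\Delta\le4^{r+1}$ be the product of
the primes up to $r+1$. Then $\Delta\theta$ is an algebraic integer, and the
discriminant $Z$ of its minimal polynomial satisfies $\log|Z|\ll r^3$. In
particular $\log d_K\ll r^3$.

Let $a_p$ be the number of prime ideals of $K$ of norm $p$, and let $f$ be as
in~\eqref{eq:sieve}. Since $\ell>Q^\eta$, the cyclotomic field $\Q(\zeta_{4f})$
is unramified at $\ell$, so it meets $K$ only in $\Q$. Hence $E:=K(\zeta_{4f})$
has Galois group $(\Z/4f\Z)^\times$ over $K$, and the Frobenius element of a
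prime ideal is its norm modulo $4f$. Also
$\log d_E\le\varphi(4f)(\log d_K+r\log4f)$. Prime ideals of degree greater than
one and norm at most $4Q+1$ number $O(r\sqrt Q)$, so (R6) gives
\[
\sum_{\substack{p\in\mathcal I(Q)\\ p\equiv1\bmod f}}a_p
=\frac{W}{\varphi(f)}+O\bigl(\sqrt Q\,(r^3+r\log Q)\bigr)
=\frac{W}{\varphi(f)}+O(Q^{4/5})\,.
\]
The sum over $f$ in~\eqref{eq:sieve} is thus $O(Q^{9/10})$, and
\begin{equation}\label{eq:ideals}
\sum_{p\in\mathcal P(Q)}a_p\le\tfrac65WV\,.
\end{equation}

Only $O(r^3)$ primes divide $Z$. Modulo any other $p\in\mathcal P(Q)$, the
polynomial $B_r$ is separable and, by Dedekind's theorem, has exactly $a_p$
roots. Now $B_r$ is an even polynomial in $x-\frac12$, so by separability
$\frac12$ is not a root, and the roots come in pairs $\{a,1-a\}$. Hence $a_p$
is either $0$ or at least $2$. By~\eqref{eq:ideals}, $B_r$ has a root modulo at
most $\frac35WV+O(Q^{3/10})$ rough primes. Comparison with~\eqref{eq:rough}
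finishes the proof.
\end{proof}

\begin{theorem}\label{thm:bern}
Assume GRH. Then $B_n$ is irreducible over $\Q$ for all but $O(X^{1-\eta/4})$
even integers $n\le X$.
\end{theorem}

\begin{proof}
It suffices to treat even $n\in(X/2,X]$. Put $Q:=\sqrt X$ and $R:=Q^{1/10}$.
Let $\mathcal A$ be the set of pairs $(p,r)$ such that $p\in\mathcal P(Q)$, the
number $r+1$ is a prime in $(R/2,R]$, and $B_r$ has no root modulo $p$. By
Prop.~\ref{prop:rootless}, $\#\mathcal A\gg QR/(\log Q)^3$. By
Prop.~\ref{prop:shift}, apart from $O(X^{1-\eta/4})$ values of $n$, at least
$X^{1/20-o(1)}$ pairs $(p,r)\in\mathcal A$ satisfy $p-1\mid n-r$.

Take a non-exceptional $n$. A positive integer up to $X$ has at most $X^{o(1)}$
divisors. Applying this to $n-r$, we see that the pairs in question involve at
least $X^{1/20-o(1)}$ distinct values of $r$. For each pair,
$k:=(n-r)/(p-1)$ satisfies $Q/9\le k\le Q/2$. Hence $r<k<p$, and
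Lemma~\ref{lem:bern} applies. Moreover $rp\le5QR<n/2$.

Suppose that $B_n$ has a factor in $\Q[x]$ of degree $d$ with $1\le d\le n/2$.
It cannot be divisible by the $p$-adic factor of degree $n-rp>n/2$, so $r$
divides $d$. Then $d$ has at least $X^{1/20-o(1)}$ divisors, which is
impossible for large $X$.
\end{proof}

\section{Concluding Remarks}

What separates Thm.~\ref{thm:euler} from the full conjecture resembles the
problem of large zeros in~\cite{LOW26}. By Lemma~\ref{lem:factor}, only
finitely many polynomials of each degree can divide an Eulerian polynomial. By
the proof of Prop.~\ref{prop:small}, each irreducible one other than $x+1$ does
so for a sparse set of indices. We cannot exclude that such a polynomial
divides $A_n$ for an isolated $n$ that is enormous in terms of its degree.

For the Bernoulli polynomials, an unconditional proof of
Prop.~\ref{prop:rootless} would remove GRH from Thm.~\ref{thm:bern}. The
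difficulty is that our bound for the discriminant of $K$ is exponentially
larger than the primes involved, which puts them outside the range of the
unconditional forms of Chebotarev's theorem known to us.

\end{document}
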